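\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\E}{\mathrm E}
\newcommand{\e}{\mathrm e}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\Ent}{\mathrm H}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title{The computational threshold of hard spheres in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The hard-sphere model describes a gas of non-overlapping balls of unit volume in $d$ dimensions. Friedrich, G\"obel, Krejca and Pappik showed that its partition function can be approximated in polynomial time for fugacity $\lambda<\e/2^d$. This range has since been extended to $(\e/8+o(1))^{d/2}$. We show that the threshold for general regions is $(3/8+o(1))^{d/2}$. In every sufficiently large fixed dimension, there is a randomized approximation algorithm with nearly quadratic running time if $\lambda\le(3/8-\delta)^{d/2}$, and approximation is NP-hard if $\lambda\ge(3/8+\delta)^{d/2}$.

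The algorithm rests on a bound for the negative eigenvalues of convolution with a ball, restricted to an arbitrary set. We prove it by a variational argument in entropic optimal transport. The reduction rests on two sets that exclude each other exponentially more strongly than either excludes itself.
\end{abstract}

\section{Introduction}

A gas of identical balls that may not overlap, and do not interact otherwise, is among the simplest continuous systems expected to have a phase transition. This is the \emph{hard-sphere model}. We consider its grand-canonical ensemble in a measurable region $\V\subseteq[0,\ell)^d$, where $\ell\ge1$. The balls have volume one, and $r$ denotes their radius. Their centers form a Poisson process on $\V$, conditioned on all distances being at least $2r$. Its intensity $\lambda$ is the \emph{fugacity}. The \emph{partition function} is
\[
Z(\V,\lambda)=\sum_{k\ge0}\frac{\lambda^k}{k!}\int_{\V^k}\prod_{i<j}\mathbf 1\{\|x_i-x_j\|\ge2r\}\,dx .
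\]
A randomized $\varepsilon$-approximation is a number that, with probability at least $3/4$, is within a factor $1\pm\varepsilon$ of $Z(\V,\lambda)$.

For the cube $\V=[0,\ell)^d$ and $\lambda\le(1-\delta)\e/2^d$, Friedrich, G\"obel, Krejca and Pappik \cite{FGKP} compute such an approximation in time polynomial in $\ell^{d/\delta^2}$ and $1/\varepsilon$. Michelen and Perkins \cite{MP} replaced $2^d$ by a connective constant and gave a near-linear sampler. Further samplers appear in \cite{AGPP,KVZ}. The largest range known to us is due to G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller \cite{GJMPPS}. Building on Kondratiev, Kuna and Ohlerich \cite{KKO}, they obtain efficient algorithms up to the \emph{spectral threshold} $\lambda_{\rm spec}=(\e/8+o(1))^{d/2}$.

We enlarge this range by an exponential factor. As in \cite{FGKP}, the dimension and the fugacity are treated as constants in running times.

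\begin{theorem}\label{thm:alg}
For every $\delta\in(0,3/8)$ there is a $d_0$ such that the following holds for all $d\ge d_0$ and
\[
\lambda\le(3/8-\delta)^{d/2}.
\]
For every measurable $\V\subseteq[0,\ell)^d$ and $\varepsilon\in(0,1]$, a randomized $\varepsilon$-approximation of $Z(\V,\lambda)$ can be computed with $\widetilde O(\ell^{2d}\varepsilon^{-2})$ operations and membership tests for $\V$.
\end{theorem}

For the cube, the running time is thus quadratic in the volume, up to logarithms. The constant $3/8$ in Theorem~\ref{thm:alg} is optimal.

\begin{theorem}\label{thm:hard}
For every $\delta>0$ there is a $d_0$ such that the following holds for all $d\ge d_0$ and $\lambda\ge(3/8+\delta)^{d/2}$. Let $\V\subseteq[0,\ell)^d$ be given as a union of boxes whose coordinates are rational multiples of $r$. Unless $\mathrm{NP}=\mathrm{RP}$, no randomized algorithm approximates $Z(\V,\lambda)$ within a factor $2$ in time polynomial in $\ell$ and the input length.
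\end{theorem}

The next three subsections describe the proofs and their relation to earlier work.

\subsection{Negative eigenvalues of the ball operator}

Let $A$ be the operator on $L^2(\R^d)$ that averages a function over balls of radius $2r$, and let $A_S=\mathbf 1_SA\mathbf 1_S$. Write $\beta_{\min}$ for the bottom of the spectrum. A Bochner identity \cite{BCDP,KKO} gives a spectral gap for the birth--death dynamics if $2^d\lambda\,\beta_{\min}(A_S)$ stays above $-1$, where $S$ is the set of positions at which a ball can be added. The spectral threshold comes from the bound $\beta_{\min}(A_S)\ge\beta_{\min}(A)=-(2/\e+o(1))^{d/2}$. Typically, however, $S$ is sparse, so that $\|A_S\|$ is small. The following theorem makes use of this.

\begin{theorem}\label{thm:spec}
For every $\gamma>2/3$ there is a $c>0$ such that, for all large $d$ and all bounded measurable $S\subseteq\R^d$,
\[
-\beta_{\min}(A_S)\le\max\{\gamma^{d/2},\ \e^{-cd}\|A_S\|\}.
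\]
\end{theorem}

A negative eigenvalue requires a function on $S$ with Fourier mass where the multiplier of $A$ is negative. We turn such a function into a path of probability measures that starts on $S$ and ends at a measure of small Fisher information. The cost of the path is an analogue of the Agmon distance \cite{Agmon}. We then optimize the path together with the frequency. Following an optimal path forward and back yields two points of $S$ at distance asymptotic to $2r$, and hence a lower bound on $\|A_S\|$.

\subsection{From eigenvalues to block dynamics}

A rearrangement argument, similar to one of Jenssen, Joos and Perkins \cite{JJP}, shows that the available space is sparse except with tiny probability. This gives the Bochner inequality up to an additive error. Such an error leaves room for bottlenecks, which we exclude by induction on the size of the region. The remaining steps, from temporal to spatial mixing and on to block dynamics, follow the pattern of \cite{HPP,MP,GJMPPS}.

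\subsection{Hardness}

Above the threshold, we construct two sets whose mutual exclusion dominates their self-exclusion. Chains of such sets have two phases, and they simulate an Ising model. As in Sly's reduction \cite{Sly}, the phases of large gadgets encode a cut. As in the planar reduction of Goldberg, Jerrum and McQuillan \cite{GJM}, the gadgets are thick pieces of a lattice and are controlled by a Peierls argument.

\subsection{Outlook}

Our results identify the base of the exponential and leave a window of width $\e^{o(d)}$. The proof gives no explicit $d_0$, so it does not improve on \cite{GJMPPS} in any specified dimension. The constants in the running time grow very quickly with $d$. Finally, Theorem~\ref{thm:hard} uses regions of complicated shape. It remains open how far beyond $(3/8)^{d/2}$ the cube itself is tractable.

\section{Preliminaries}

From now on we rescale so that $2r=1$. Volumes $|U|$ and integrals over $\R^d$ refer to Lebesgue measure divided by the volume of the unit ball. The intensity then becomes $z=2^d\lambda$, and the threshold becomes $z=(3/2)^{d/2}$. We call $z|U|$ the \emph{mass} of $U$, and we write $B_x$ for the open unit ball around $x$.

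\subsection{The Gibbs distribution}

Let $Z(U)$ and $\mu_U$ be the partition function and the Gibbs distribution of a bounded region $U$. The \emph{weight} of a set of configurations is its contribution to $Z(U)$. For a configuration $\eta$, the \emph{free set} is $F=U\setminus\bigcup_{x\in\eta}B_x$.

We use three standard facts. First, $\mu_U$ is stochastically dominated by the Poisson process. Second, given the points outside a subregion, the points inside follow the Gibbs distribution of its unblocked part. As $Z\ge1$, the conditional probability of an event in the subregion is at most its weight. Third, the Georgii--Nguyen--Zessin identity states that
\begin{equation}\label{eq:gnz}
\E\sum_{x\in\eta}g(x,\eta-x)=z\,\E\int_Fg(x,\eta)\,dx .
\end{equation}

\subsection{The ball operator and the heat semigroup}

We call $\tau=\|\xi\|^2/d^2$ the \emph{frequency} of $\xi\in\R^d$, and $\Pi_\tau$ is the Fourier projection onto frequencies at most $\tau$. The multiplier of $A$ is
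\[
\widehat A(\xi)=\Gamma(\tfrac d2+1)(2/\|\xi\|)^{d/2}J_{d/2}(\|\xi\|)=\prod_k(1-\|\xi\|^2/j_k^2).
\]
The zeros of the Bessel function satisfy $j_k>d/2$ and $\sum_kj_k^{-2}=1/(2d+4)$, and $|J_{d/2}|\le1$. Hence
\begin{equation}\label{eq:fourier}
\widehat A\ge\e^{-d\tau}\ \ (\tau\le\tfrac18),\qquad
\widehat A\ge0\ \ (\tau\le\tfrac14),\qquad
|\widehat A|\le\e^{-d\omega(\tau)+o(d)}\ \ (\tau\ge\tfrac14),
\end{equation}
where $\omega(\tau)=\frac12+\frac14\ln\tau$. We extend $\omega$ to an increasing $C^1$ function on $[0,\infty)$. For $\tau=y(1-y)$ with $0\le y<1/2$, we set
\begin{equation}\label{eq:omega}
\omega(\tau)=y+\tfrac12\ln(1-y),\quad\text{so that}\quad
\omega'(\tau)=\frac1{2(1-y)},\quad\omega''(\tau)=\frac{\omega'(\tau)^2}{1/2-y}.
\end{equation}

Let $p_t$ be the centered Gaussian density with covariance $(t/d)I$, and let $P_t$ be convolution with $p_t$. The multiplier of $P_t$ is $\e^{-dt\tau/2}$, and
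\begin{equation}\label{eq:heat}
\tfrac2d\ln p_t(x)=1-\ln t-\|x\|^2/t+o(1).
\end{equation}
Borell's reverse hypercontractive inequality \cite{Borell}, with exponents $1/4$ and $-1/2$, states that for $f\ge0$
\begin{equation}\label{eq:borell}
P_t\big[(P_tf)^{-1/2}\big]\le\big(P_{2t}[f^{1/4}]\big)^{-2}.
\end{equation}

\subsection{Entropic transport}

Let $(X,Y)$ have joint density $\pi$ and marginal densities $\mu,\nu$. Its \emph{action} for \emph{duration} $u>0$ is the random variable
\[
a_u(X,Y)=\frac1d\ln\frac{\pi(X,Y)}{\mu(X)p_u(X-Y)}+\frac1d\ln\frac{\pi(X,Y)}{\nu(Y)p_u(X-Y)} .
\]
Let $\mathcal J(\mu)=(2d)^{-2}\int\|\nabla\ln\mu\|^2d\mu$ be the rescaled Fisher information. A \emph{curve} is a weak solution $(\mu_s,v_s)_{0\le s\le u}$ of $\partial_s\mu_s+\nabla\cdot(\mu_sv_s)=0$. Its \emph{energy} is the sum of the kinetic part $\int_0^u\!\int\|v_s\|^2d\mu_s\,ds$ and the potential part $\int_0^u\mathcal J(\mu_s)\,ds$. We use the Benamou--Brenier formula for the entropic cost in the following form.

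\begin{theorem}[{\cite{CGP}, \cite[Section 5]{GLR}}]\label{thm:bb}
Let $\mu,\nu$ have finite entropy and finite second moments. The minimum of $\E\,a_u$ over couplings of $\mu$ and $\nu$ equals the infimum of the energy over curves of duration $u$ from $\mu$ to $\nu$.
\end{theorem}

Slowing a curve down by a factor $\gamma$ divides the kinetic part by $\gamma$ and multiplies the potential part by $\gamma$. By convexity, convolving a curve with $p_t$ does not increase its energy. The heat flow $P_s\mu$ has squared speed $\mathcal J(P_s\mu)$, and the Blachman--Stam inequality \cite{Blachman} gives
\begin{equation}\label{eq:stam}
1/\mathcal J(P_s\mu)\ge1/\mathcal J(\mu)+4s .
\end{equation}

\section{Bounding negative eigenvalues}

We prove Theorem~\ref{thm:spec} by contradiction, so we fix bounded sets $S=S_d$ of positive volume for infinitely many $d$. All random variables in this section are sequences indexed by $d$. To avoid subsequences, we take limits in $d$ along a fixed nonprincipal ultrafilter. An event holds \emph{whp} if its probability tends to $1$. It is \emph{non-negligible} if its probability has a positive limit. We write $Y\lesssim Y'$ if, for each $\varepsilon>0$, we have $Y\le Y'+\varepsilon$ whp. By $o_\delta(1)$ we denote a quantity that is independent of $d$ and vanishes as $\delta\to0$, with all other parameters fixed.

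For probability densities $Q,Q'$ and $Y\sim Q$, Markov's inequality gives
\begin{equation}\label{eq:markov}
\Pr\big[\tfrac1d\ln(Q(Y)/Q'(Y))<-t\big]\le\e^{-dt}.
\end{equation}
Thus both summands of an action are $\gtrsim0$, and their negative parts have mean at most $1/d$.

\subsection{Routes and their cost}

\begin{definition}
A \emph{route} consists of random points $X_0,\dots,X_n$ with $X_0\in S$, and of durations $u_1,\dots,u_n>0$. Neither $n$ nor the durations depend on $d$. Step $k$ has action $a_k=a_{u_k}(X_{k-1},X_k)$, \emph{rate} $a_k/u_k$ and \emph{$\tau$-cost} $(a_k-\tau u_k)_+$. The cost of the route is the sum over its steps, and its \emph{mesh} is $\max_ku_k$. The route is \emph{regular} if each $X_k$ has bounded density and support, and each $a_k$ converges in mean to a constant, which we also denote by $a_k$.
\end{definition}

Only the laws of consecutive pairs matter. We may therefore take routes to be Markov chains, and we may append any coupling whose first marginal is the law of the last point.

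\begin{lemma}\label{lem:ops}
The following operations are available.
\begin{enumerate}
\item \emph{Regularizing.} Suppose that the actions of a route are bounded on a non-negligible event. Conditioning on a suitable subevent gives a regular route whose vector of actions is a limit of values taken on that event.
\item \emph{Merging.} Let $X,Y,Z$ be a Markov chain. Let $\e^{d\Gamma}$ be the ratio of the conditional density of $Y$, given $X$ and $Z$, to the Brownian bridge density $p_u(X-Y)p_v(Y-Z)/p_{u+v}(X-Z)$. Then $\Gamma\gtrsim0$ and $a_{u+v}(X,Z)=a_u(X,Y)+a_v(Y,Z)-2\Gamma$.
\item \emph{Subdividing.} If $Y$ is drawn from the Brownian bridge between $X$ and $Z$, then $a_u(X,Y)+a_v(Y,Z)\lesssim a_{u+v}(X,Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), the pigeonhole principle gives a subevent of probability at least $d^{-n-1}$ that confines each action to an interval of length $1/d$. We may also require that the points and their densities are bounded on it, by a number depending on $d$. Conditioning multiplies each density by at most $d^{n+1}$. Together with \eqref{eq:markov}, this shows that the actions change by $o(1)$ in mean.

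For (b), write the joint density as $\pi_{XY}\pi_{YZ}/\mu_Y$, and apply \eqref{eq:markov} to get the sign of $\Gamma$. For (c), apply \eqref{eq:markov} to the joint density and $\pi_{XY}\pi_{YZ}/\mu_Y$.
\end{proof}

For $\tau,\rho\ge0$, consider the infimum of the $\tau$-cost over regular routes of mesh at most $\delta$ whose last step has rate at most $\rho+\delta$. Let $\Psi_\tau(\rho)\in[0,\infty]$ be its limit as $\delta\downarrow0$. This function of $\rho$ is non-increasing and right-continuous. We set
\[
\Psi(\tau)=\Psi_\tau(\tau)\qquad\text{and}\qquad\Theta(\tau)=\Psi(\tau)+\omega(\tau).
\]

\begin{lemma}\label{lem:mass}
Every unit vector $f\in L^2(S)$ satisfies $\lim-\frac1d\ln\|\Pi_\tau f\|^2\ge\Psi(\tau)$. Moreover, $\Theta$ attains its minimum on every closed half-line in $[0,\infty)$.
\end{lemma}

\begin{proof}
Suppose that $\|\Pi_\tau f\|^2\ge\e^{-dc}$, and let $g=\Pi_\tau f/\|\Pi_\tau f\|$. Then $\|\mathbf 1_Sg\|^2\ge\langle f,g\rangle^2\ge\e^{-dc}$. As $g$ is band-limited, we can define $g_k=|P_{-k\delta}g|$. These functions satisfy $g_{k-1}\le P_\delta g_k$ and $\|g_k\|^2\le\e^{dk\delta\tau}$.

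Draw $X_0$ with density proportional to $\mathbf 1_Sg_0^2$, and then $X_k$ with density proportional to $p_\delta(\cdot-X_{k-1})g_k$. Let $\mu_k$ be the density of $X_k$, and let $L_k=\frac1d\ln(\mu_k/g_k^2)(X_k)$. Then $a_k\le L_{k-1}-L_k$ and $L_0\le c$, while $L_k\gtrsim-k\delta\tau$ by \eqref{eq:markov}. Hence $a_1+\dots+a_k\lesssim c+k\delta\tau$. Take more than $c/\delta^2$ steps, regularize, and stop after the first step of rate at most $\tau+\delta$. The $\tau$-cost is at most $c+\delta^2$, so $\Psi(\tau)\le c$.

For the second claim, stop a route for $\Psi(\tau+\eta)$ after its first step of rate at most $\tau+\sqrt\eta$. This shows that $\Psi_\tau(\tau+\sqrt\eta)\le\Psi(\tau+\eta)/(1-\sqrt\eta)$. So the non-increasing function $\Psi$ is right-continuous. Therefore $\Theta$ is lower semicontinuous, and it tends to infinity.
\end{proof}

\subsection{Completing a route by the heat flow}

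Let $h(y)=\operatorname{artanh}y-y$. For $\tau>0$, set $G_\tau(\rho)=h(\sqrt{1-\tau/\rho})$ if $\rho\ge\tau$, and $G_\tau(\rho)=0$ otherwise. For $\rho>\tau$ we have $G_\tau'(\rho)=\sqrt{\rho-\tau}/(2\rho^{3/2})$.

\begin{observation}\label{obs}
Let $K\ge1$, and let $c\in\R$ satisfy $c\le\Psi_\tau+KG_\tau$ everywhere. In any route of mesh at most $\delta$, the rate $R$ of a step and the $\tau$-cost $C$ of the steps before it satisfy $C+KG_\tau(R)\gtrsim c-o_\delta(1)$.
\end{observation}

Indeed, otherwise we regularize and let $\delta\to0$. The rates stay bounded because $G_\tau$ tends to infinity, and a limit point of them violates the hypothesis.

\begin{lemma}\label{lem:heat}
For all $\tau>0$ and $\rho\ge0$, we have $\Psi(\tau)\le\Psi_\tau(\rho)+G_\tau(\rho)$.
\end{lemma}

\begin{proof}
Write $G=G_\tau$ and fix $K>1$. We may assume that $\Psi_\tau$ is finite somewhere. Then $\Psi_\tau+KG$ attains its minimum at some $\rho\ge\tau$. It suffices to exclude $\rho>\tau$, since we can then let $K\downarrow1$.

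Take a regular route with mesh at most $\delta$, cost at most $\Psi_\tau(\rho)+\delta$ and last rate at most $\rho+\delta$. Let $\mu$ be the law of its last point. Fix a small $b>0$. After changing $b$ by at most $\delta$, we may assume that it is a multiple of the last duration. By Theorem~\ref{thm:bb}, the last step gives a curve of duration and energy $O(\delta)$ that joins $\mu$ to some $\bar\mu$ with $\mathcal J(\bar\mu)\le\rho+2\delta$. We construct three couplings.

\textbf{Coupling 1.} Move from $P_b\mu$ to $P_b\bar\mu$ along the convolved curve, wait, and return, in total time $\sqrt\delta$. By Theorem~\ref{thm:bb} and \eqref{eq:stam}, there is a coupling of $P_b\mu$ with itself whose rate $R$ satisfies
\[
\E R\le\rho-4\rho^2b+O(b^2)+o_\delta(1).
\]

\textbf{Coupling 2.} Move from $\mu$ to $\bar\mu$, along the heat flow to $P_b\bar\mu$, and on to $P_b\mu$, in total time $t=b\sqrt{\rho/(\rho-\tau)}$. This gives a coupling of $\mu$ and $P_b\mu$ whose action $a$ satisfies
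\[
\E a-\tau t\le\rho(b^2/t+t)-\tau t+o_\delta(1)=4\rho^2b\,G'(\rho)+o_\delta(1).
\]

\textbf{Coupling 3.} Let $W\sim\mu$, and obtain $W'$ by adding independent noise with density $p_b$. We claim that $a_b(W,W')=\frac1d\ln(\mu(W)/P_b\mu(W'))\lesssim13\rho b$. Traverse the last step back and forth for time $2b$, and merge. We get a coupling $\pi$ of $\mu$ with itself, and both summands of its action are $\lesssim2b(\rho+\delta)$. So on a set of $\pi$-measure $1-o(1)$,
\[
\pi(x,y)\le\tfrac12\e^{3d\rho b}\mu(x)^{3/4}\mu(y)^{1/4}p_{2b}(x-y).
\]
Integrating over $y$ gives $P_{2b}[\mu^{1/4}](W)\ge\e^{-3d\rho b}\mu(W)^{1/4}$ whp. The claim follows from \eqref{eq:borell} and Markov's inequality.

Now append Coupling 3, finely subdivided, and then Coupling 1 to the route. Observation~\ref{obs} gives $K(G(\rho)-G(R))\lesssim13\rho b+o_\delta(1)$. Hence $R\gtrsim\rho-O(b)$.

Next use Coupling 2 in place of Coupling 3, and let $C$ be the cost of its subdivision. The law of $R$ is unchanged, so Observation~\ref{obs} gives
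\[
C\gtrsim K\big(G'(\rho)-O(b)\big)(\rho-R)_+-o_\delta(1).
\]
If all steps of the subdivision have rate at least $\tau$, then $C\lesssim a-\tau t$. Otherwise $KG(\rho)-o_\delta(1)\lesssim C\lesssim a$. Since $t=O(b)$, both cases give $a-\tau t\gtrsim(1-O(b))C$. Taking expectations and letting $\delta\to0$, we obtain $4\rho^2b\,G'(\rho)\ge4K\rho^2b\,G'(\rho)-O(b^2)$. This is false for small $b$.
\end{proof}

Observation~\ref{obs} now applies with $K=1$. If $\Psi(\tau)<\infty$, then the rate $R$ of a step and the $\tau$-cost $C$ before it satisfy
\begin{equation}\label{eq:prefix}
C+G_\tau(R)\gtrsim\Psi(\tau)-o_\delta(1).
\end{equation}

\subsection{The shape of optimal routes}

Fix $\tau>0$ with $\Psi=\Psi(\tau)<\infty$. For each $\delta$, choose a regular route of mesh at most $\delta$ and cost $\Psi+o_\delta(1)$ in which the last step is the first one of rate at most $\tau+\delta$. Let $X(s)$ be the last point reached by time $s$, and let $\psi_\delta(s)$ be the cost of the remaining steps. By Helly's selection theorem, along a sequence $\delta\to0$ the functions $\psi_\delta$ converge pointwise to a non-increasing function $\psi$ with $\psi(0)=\Psi$. We set $\sigma=\inf\{s\ge0:\psi(s)=0\}$.

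We call an interval $[s,s+u]$ \emph{short} if $\psi(s+u)>4\tau u$. Part (b) of the next lemma plays the role of energy conservation for Schr\"odinger bridges; compare \cite{CT}.

\begin{lemma}\label{lem:local}
Let $[s,s+u]$ be short, let $p=\psi(s)-\psi(s+u)$, and let $\mu,\nu$ be the laws of $X(s)$ and $X(s+u)$. The following hold up to errors $o_\delta(1)$.
\begin{enumerate}
\item For $0<v\le2u$, every coupling of $\mu$ and $\nu$ has $a_v\gtrsim p+\tau v$. Every coupling of $\nu$ with itself has $a_v\gtrsim\tau v$.
\item Some curve of duration $u$ from $\mu$ to $\nu$ has kinetic part $p/2$ and potential part $p/2+\tau u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $a_v\le p+\tau v-\varepsilon$ on a non-negligible event. Substitute this coupling for the interval, subdivide it, and regularize. The cost up to the end of the new part is at most $\Psi-\psi(s+u)+\tau v+o_\delta(1)$, which is bounded away from $\Psi$. By \eqref{eq:prefix}, all new steps have rate above $\tau$. So the whole route costs at most $\Psi-\varepsilon+o_\delta(1)$, a contradiction. Inserting a coupling of $\nu$ with itself proves the second statement in the same way.

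For (b), apply Theorem~\ref{thm:bb} to each step and concatenate. This gives a curve whose parts satisfy $\mathcal K+\mathcal U\le p+\tau u$. By rescaling time and applying (a), we get $\mathcal K/\gamma+\gamma\,\mathcal U\ge p+\gamma\tau u$ for $0<\gamma\le2$. In the limit $\delta\to0$, equality holds at $\gamma=1$. The derivatives then agree there, that is, $\mathcal U-\mathcal K=\tau u$.
\end{proof}

\begin{lemma}\label{lem:clock}
If $\psi$ is differentiable at $s\in(0,\sigma)$, then $\psi(s)\le G_\tau(\tau+|\psi'(s)|/2)$. Consequently,
\[
h^{-1}(\psi(s))\le h^{-1}(\Psi)-2\tau s\qquad\text{for }0\le s<\sigma .
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:local}(b) to $[s,s+u]$ for small $u$. The curve has energy $O(u)$ and passes through some $\bar\mu$ with $\mathcal J(\bar\mu)\le\rho=\tau+p/(2u)+o_\delta(1)$. Continue the route from $X(s)$ by a subdivided coupling to $\bar\mu$ of mean action $O(u)$. Then add a coupling of $\bar\mu$ with itself that has duration $\delta$ and mean rate at most $\rho$. By Markov's inequality, on a non-negligible event the action of the first is at most $\sqrt u$ and the rate of the second is at most $\rho+u^{1/4}$. Now \eqref{eq:prefix} gives $\psi(s)\le\sqrt u+G_\tau(\rho+u^{1/4})+o_\delta(1)$. Let $\delta\to0$ and then $u\to0$.

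With $y=h^{-1}\circ\psi$, this bound reads $|\psi'|\ge2\tau y^2/(1-y^2)=2\tau h'(y)$. So the monotone function $y$ satisfies $y'\le-2\tau$ almost everywhere on $(0,\sigma)$.
\end{proof}

The constant $3/2$ enters through the identity $h(\frac12)+\omega(\frac14)=\frac12\ln\frac32$.

\begin{lemma}\label{lem:min}
Suppose that $\tau>0$ minimizes $\Theta$ on $[0,\infty)$ and that $\Theta(\tau)<\frac12\ln\frac32$. Then $\sigma=\omega'(\tau)$ and $\tau<1/4$, and $|\psi'|$ takes arbitrarily small values on $(0,\sigma)$.
\end{lemma}

\begin{proof}
\textbf{Claim 1: $\sigma=\omega'(\tau)$.} By Lemma~\ref{lem:clock}, $\sigma$ is finite. Let $s>\sigma$, and stop the route after its first step of rate at most $\tau+\eta$. Passing from $\tau$ to $\tau-\eta$ adds at most $\eta s$ to the cost before time $s$. Apart from the last step, it at most doubles the cost after time $s$, which is $o_\delta(1)$. So $\Psi_{\tau-\eta}(\tau+\eta)\le\Psi+\eta\sigma$. Lemma~\ref{lem:heat} gives $\Psi(\tau-\eta)\le\Psi+\eta\sigma+O(\eta^{3/2})$, and minimality implies $\sigma\ge\omega'(\tau)$.

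Now let $s<\sigma$ and $G_\tau(\tau+\eta)<\psi(s)$. By \eqref{eq:prefix}, all steps before time $s$ have rate above $\tau+\eta$. Hence $\Psi(\tau+\eta)\le\Psi-\eta s$, and minimality implies $s\le\omega'(\tau)$.

\textbf{Claim 2: $\tau<1/4$.} Otherwise $2\tau\sigma=1/2$ by Claim 1. Then $\Psi\ge h(1/2)$ by Lemma~\ref{lem:clock}, and so $\Theta(\tau)\ge\frac12\ln\frac32$.

\textbf{Claim 3: $\inf|\psi'|=0$.} Suppose that $|\psi'|\ge\kappa>0$ almost everywhere on $(0,\sigma)$. We show that slowing down the end of the route decreases $\Theta$. Fix $U\in(0,\sigma]$. For small $\eta$, set
\[
s_0=\sigma-U,\qquad s_1=\sigma-2G_\tau(\tau+\eta)/\kappa,\qquad\gamma=1+\eta U/\psi(s_0).
\]
Then $\psi(s_1)\ge2G_\tau(\tau+\eta)$, and $G_\tau(\tau+\eta)$ is of order $\eta^{3/2}$.

Split $[s_0,s_1]$ into short intervals of length $u\le\eta^2$. Replace each by the coupling that we get by slowing down the curve of Lemma~\ref{lem:local}(b) by the factor $\gamma$. Up to $o_\delta(1)$, its excess $a_{\gamma u}-\gamma\tau u-p$ is $\gtrsim0$ and has mean at most $p(\gamma-1)^2/2$. So on a non-negligible event, the total excess is at most $\psi(s_0)(\gamma-1)^2/2+\eta^3$. Subdivide, and regularize on this event.

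All steps up to the end of the new part have rate above $\tau+\eta$. Indeed, the first exception would be preceded by cost at most $\Psi-\psi(s_1)+O(\eta^2)$, contrary to \eqref{eq:prefix}. These steps take time $s_1+(\gamma-1)(s_1-s_0)$. Therefore
\[
\Psi(\tau+\eta)\le\Psi-\eta\sigma-\frac{\eta^2U^2}{2\psi(s_0)}+O(\eta^{5/2}).
\]
Write $\tau=y(1-y)$ with $y=2\tau\sigma=\frac12-x$. Minimality and \eqref{eq:omega} give
\begin{equation}\label{eq:second}
\psi(\sigma-U)\ge U^2/\omega''(\tau)=xU^2/\sigma^2 .
\end{equation}

On the other hand, $\omega(\frac14)-\omega(\tau)=x-\frac12\ln(1+2x)\le x^2$. So the hypothesis gives $\Psi<h(\frac12)+x^2<0.05+x^2$. Taking $U=\sigma$ in \eqref{eq:second} yields $x<0.06$. We may therefore take $U=x/\tau=2x\sigma/y$, and \eqref{eq:second} gives $\psi(\sigma-U)\ge16x^3$. As $h$ is convex with $h'(\frac12)=\frac13$, we have $h^{-1}(\Psi)\le\frac12+3x^2$. Lemma~\ref{lem:clock} and the bound $h(t)\le t^3/(3-3t^2)$ now give
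\[
\psi(\sigma-U)\le h\big(\tfrac12+3x^2-y+2x\big)\le h(3.2x)<12x^3,
\]
a contradiction.
\end{proof}

\subsection{Returning at unit distance}

\begin{lemma}\label{lem:return}
Under the hypotheses of Lemma~\ref{lem:min}, for every $\varepsilon>0$ there are unit vectors $f\in L^2(S)$ with
\[
\iint_{\|x-y\|<1+\varepsilon}f(x)f(y)\,dx\,dy\ge\e^{-d(\Theta(\tau)+\varepsilon)} .
\]
\end{lemma}

\begin{proof}
Choose $s\in(0,\sigma)$ with $|\psi'(s)|<\kappa$. By Lemma~\ref{lem:clock}, $\psi(s)\to0$ as $\kappa\to0$, and hence $s\to\sigma$. Take $u=s/n$ so small that $\psi(s-u)-\psi(s)<\kappa u$ and all intervals of length $2u$ in $[0,s]$ are short. Let $Y_k=X(ku)$ for $k\le n$. Extend this Markov chain by its time reversal to $Y_0,\dots,Y_{2n}$, so that $Y_0,Y_{2n}\in S$. Put $\Delta_k=Y_k-Y_{k-1}$. We write $\approx$ for equality up to $o_\delta(1)$, whp.

By merging, the steps of this chain have bounded action. A Gaussian tail bound then shows that they have bounded length. So by \eqref{eq:heat}, rounding their durations to $u$ is harmless. With Lemma~\ref{lem:local}(a), we get
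\[
a_u(Y_{k-1},Y_k)\approx\psi((k-1)u)-\psi(ku)+\tau u\qquad(k\le n).
\]
Changing the duration to $\gamma u$ adds $\ln\gamma+(\gamma^{-1}-1)\|\Delta_k\|^2/u$ to the action. By Lemma~\ref{lem:local}(a), this is $\gtrsim(\gamma-1)\tau u-o_\delta(1)$. Letting $\gamma\to1$ from both sides gives
\begin{equation}\label{eq:len}
\|\Delta_k\|^2\approx u-\tau u^2 .
\end{equation}
By symmetry, this holds for all $k\le2n$.

Let $\Gamma_k$ be the quantity of Lemma~\ref{lem:ops}(b) for $Y_{k-1},Y_k,Y_{k+1}$. The two statements of Lemma~\ref{lem:local}(a) give $\Gamma_k\approx0$ for $k\ne n$ and $\Gamma_n\lesssim\kappa u$. Given all other points, the law of $Y_k$ has density $\e^{d\Gamma_k}$ with respect to the Brownian bridge. Under the bridge, $\Delta_{k+1}-\Delta_k$ is a centered Gaussian with covariance $(2u/d)I$. Let $V$ be a bounded vector determined by the points other than $Y_k$. Gaussian tail bounds give
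\begin{align}
\|\Delta_{k+1}-\Delta_k\|^2\approx2u,\qquad\langle\Delta_{k+1}-\Delta_k,V\rangle&\approx0&&(k\ne n),\label{eq:orth}\\
|\langle\Delta_{k+1}-\Delta_k,V\rangle|&\lesssim2u\sqrt\kappa\,\|V\|&&(k=n).\label{eq:mid}
\end{align}

By \eqref{eq:len} and \eqref{eq:orth}, $\langle\Delta_i,\Delta_j\rangle\approx-\tau u^2$ for consecutive $i,j$ in the same half of the chain. Taking $V=\Delta_i$ extends this to all distinct $i,j$ in the same half. Likewise, the products with $i\le n<j$ share one value $q$. Taking $V=Y_{n-1}-Y_0$ in \eqref{eq:mid} gives $(n-1)(q+\tau u^2)=O(u\sqrt\kappa)$. Summing all products, we obtain whp
\[
\|Y_{2n}-Y_0\|^2=2s-4\tau s^2+O(\sqrt\kappa)+o_\delta(1).
\]
By \eqref{eq:omega}, $2\sigma-4\tau\sigma^2=1$. So the distance is arbitrarily close to $1$ if $\kappa$ and then $\delta$ are small.

Let $f^2$ be the density of $Y_0$, and let $\pi$ be that of $(Y_0,Y_{2n})$. Merging gives $a_{2s}(Y_0,Y_{2n})\lesssim2\Psi+2\tau s$. So on a set of $\pi$-measure $1-o(1)$,
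\[
\pi(x,y)\le\e^{d(\Psi+\tau\sigma+\varepsilon/2)}f(x)f(y)\,p_{2s}(x-y).
\]
By \eqref{eq:omega} and \eqref{eq:heat}, $p_{2\sigma}$ equals $\e^{d(\omega(\tau)-\tau\sigma)+o(d)}$ on the unit sphere. Integrating the last display over the typical pairs proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
If the theorem fails, there are sets $S=S_d$ for which both $\|A_S\|$ and $-\beta_{\min}(A_S)$ equal $\e^{-d(\theta+o(1))}$, with $\theta<\frac12\ln\frac32$. Let $\Theta_0$ and $\Theta_1$ be the minima of $\Theta$ on $[0,\infty)$ and on $[1/4,\infty)$. Split the frequencies above $1/4$ into short intervals and a far tail. By \eqref{eq:fourier} and Lemma~\ref{lem:mass}, every unit vector $f\in L^2(S)$ satisfies
\begin{equation}\label{eq:neg}
\lim-\tfrac1d\ln\langle f,A_-f\rangle\ge\Theta_1,
\end{equation}
where $A_-$ is the negative part of $A$. Hence $\Theta_1\le\theta$. By Lemma~\ref{lem:min}, $\Theta_0<\Theta_1$. We reach a contradiction by showing that $\theta\le\Theta_0$.

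\textbf{Case 1: $\Psi(0)=\Theta_0$.} Take a regular route with total action at most $\Theta_0+\delta$ and last rate at most $\delta$. Traverse its last step back and forth for time about $\delta^{-1/2}$, and then reverse the route. Let $f^2$ be the density of $X_0$. Merging and integrating as above gives $\langle f,P_Tf\rangle\ge\e^{-d(\Theta_0+o_\delta(1))}$ for some $T\ge\delta^{-1/2}$. Frequencies above $\delta^{1/4}$ contribute at most $\exp(-d\delta^{-1/4}/2)$. So $\|\Pi_{\delta^{1/4}}f\|^2\ge\e^{-d(\Theta_0+o_\delta(1))}$. By \eqref{eq:fourier} and \eqref{eq:neg}, a bound of the same form holds for $\langle f,Af\rangle$.

\textbf{Case 2: $\Psi(0)>\Theta_0$.} Dilating $S$ by $1+\varepsilon$ replaces $\Psi(\tau)$ by $\Psi((1+\varepsilon)^2\tau)$. This does not increase $\Theta$ and leaves $\Theta(0)$ unchanged. So Lemma~\ref{lem:return} applies to the dilated sets. It gives $(1+\varepsilon)^d\|A_S\|\ge\e^{-d(\Theta_0+\varepsilon)}$, and we let $\varepsilon\to0$.
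\end{proof}

\section{Approximation below the threshold}

In this section, $z\le\zeta^{d/2}$ for a fixed $\zeta\in(1,3/2)$, and $d$ is large. We tile $\R^d$ by cubic \emph{cells} of side $1/d$. A cell has mass at most $1$ and holds at most one point. A region $U$ is \emph{small} if it meets at most $N_0=\e^{3d^3}$ cells.

\subsection{Birth--death dynamics in small regions}

Let $D_xf(\eta)=f(\eta+x)-f(\eta)$. The birth--death dynamics on $U$ has generator
\[
\cL_Uf(\eta)=\sum_{x\in\eta}\big(f(\eta-x)-f(\eta)\big)+z\int_FD_xf\,dx .
\]
This operator is bounded, and by \eqref{eq:gnz} it is self-adjoint on $L^2(\mu_U)$. We write $T_t$ for its semigroup. Its Dirichlet form is
\[
\cE_U(f)=z\,\E\int_F(D_xf)^2dx=\E\sum_{x\in\eta}\big(f(\eta)-f(\eta-x)\big)^2 .
\]

\begin{lemma}\label{lem:bochner}
If $U$ is small and $0\le f\le1$, then $\cE_U(T_tf)\le N_0\e^{-t}+2\e^{-d^4}$.
\end{lemma}

\begin{proof}
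We start with the computation of \cite{BCDP,KKO}. For $x\in F$,
\[
D_x\cL_Uf=-D_xf+\cL_{U\setminus B_x}D_xf-z\int_{F\cap B_x}D_yf\,dy .
\]
Given $x\in F$, the configuration has law $\mu_{U\setminus B_x}$, under which $\cL_{U\setminus B_x}$ is negative semidefinite. Hence
\begin{equation}\label{eq:bochner}
\E(\cL_Uf)^2=-z\,\E\int_FD_xf\,D_x\cL_Uf\,dx\ge\cE_U(f)+z^2\,\E\langle Df,A_FDf\rangle .
\end{equation}

Let $F'$ be the set of $x\in F$ with $z|F\cap B_x|\le d^5$. Then $z\|A_{F'}\|\le d^5$. Theorem~\ref{thm:spec} with $\gamma\in(2/3,1/\zeta)$ gives $z\beta_{\min}(A_{F'})\ge-1/2$.

If $x\in F\setminus F'$, then $F\cap B_x$ has at least the volume of a ball of radius $\sqrt{2/3}$. The distance between two uniform points of that ball concentrates exponentially around $\sqrt{4/3}>1$. By the Riesz rearrangement inequality, two uniform points of $F\cap B_x$ are therefore within distance $1$ with probability $\e^{-\Omega(d)}$. So for $k=d^4$, at least half of all $k$-tuples in $F\cap B_x$ are valid configurations. Applying \eqref{eq:gnz} $k$ times gives
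\[
\tfrac12d^{5k}\Pr[x\in F\setminus F']\le k!\,\Pr[\eta\text{ has exactly $k$ points in }B_x]\le d^{4k}.
\]
Thus pairs with a point outside $F'$ contribute at most $2z^2\E|F\setminus F'|\le\e^{-d^4}$ in absolute value to \eqref{eq:bochner}. We conclude that $\E(\cL_Uf)^2\ge\frac12\cE_U(f)-\e^{-d^4}$. Applied to $T_tf$, this reads $\frac{d}{dt}\cE_U(T_tf)\le-\cE_U(T_tf)+2\e^{-d^4}$. Finally, $\cE_U(f)\le N_0$.
\end{proof}

Next we exclude bottlenecks, so that a small Dirichlet form implies a small variance.

\begin{lemma}\label{lem:var}
If $U$ is small, $0\le f\le1$ and $t=d^4$, then $\Var(T_tf)\le\e^{-d^4/5}$.
\end{lemma}

\begin{proof}
Consider all regions $U$ that meet at most $N$ cells and all events $\mathcal S$ with $\mu_U(\mathcal S)\in[\frac13,\frac23]$. Let $\Phi_N$ be the infimum of $\cE_U(\mathbf 1_{\mathcal S})$ over these, capped at $1$. In particular $\Phi_0=1$.

\textbf{Claim 1.} If $U$ meets at most $N$ cells and $\mu_U(\mathcal S)=p\in(0,\frac12]$, then $\cE=\cE_U(\mathbf 1_{\mathcal S})\ge p^2\Phi_N/(32N^2)$.

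Draw $\eta\sim\mu_U$, and let $\eta_i$ be its part in the first $i$ cells. Let $U_i$ be the part of $U$ in the other cells that $\eta_i$ does not block. Given $\eta_i$, the rest of $\eta$ has law $\mu_{U_i}$. Put $f_i=\mathbf 1_{\mathcal S}(\eta_i\cup\cdot)$ and $q_i=Z(U_i)/Z(U_{i-1})$. Given $\eta_{i-1}$, the outcome in cell $i$ has density $q_i$ with respect to a measure of total mass at most $2$. Thus $\Pr[q_i<q]\le2q$. The second formula for the Dirichlet form gives
\[
\E\,\cE_{U_i}(f_i)\le\cE\qquad\text{and}\qquad\E\sum_i\mu_{U_i}(|f_i-f_{i-1}|)\le\cE .
\]
By Markov's inequality and a union bound, some $\eta\in\mathcal S$ satisfies, for all $i$,
\[
q_i\ge p/(8N),\qquad\cE_{U_{i-1}}(f_{i-1})\le4N\cE/p,\qquad\mu_{U_i}(|f_i-f_{i-1}|)\le4\cE/p .
\]
We may assume that $4\cE/p<1/3$. For $i=1,2,\dots$, shrink $U_{i-1}$ continuously to $U_i$ while following the mean of $f_{i-1}$, and then switch to $f_i$. The mean moves from $p$ to $1$ with jumps smaller than $1/3$. So $\mu_{U'}(f_{i-1})\in[\frac13,\frac23]$ for some $i$ and some $U_i\subseteq U'\subseteq U_{i-1}$. Then $\Phi_N\le\cE_{U'}(f_{i-1})\le\cE_{U_{i-1}}(f_{i-1})/q_i\le32N^2\cE/p^2$.

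\textbf{Claim 2.} For an absolute constant $c>0$, we have $\Phi_N\ge c\,\Phi_{N-1}/N^2$.

Let $\mu_U(\mathcal S)\in[\frac13,\frac23]$ and $\cE=\cE_U(\mathbf 1_{\mathcal S})\le\frac16$. Remove one cell from $U$ to get $U'$. As $1\le Z(U)/Z(U')\le2$, we have $\cE_{U'}(\mathbf 1_{\mathcal S})\le2\cE$. Deleting the point in that cell shows that $\mu_U(\mathcal S)\le\cE+2\mu_{U'}(\mathcal S)$, and likewise for the complement. So both events have $\mu_{U'}$-probability at least $1/12$, and Claim 1 applies to $U'$.

Now apply Claim 1 to the level sets of a function $0\le f\le1$, or to their complements. We have $\Var f\le\int_0^1\Var\mathbf 1_{\{f>s\}}\,ds$ and $\int_0^1\cE_U(\mathbf 1_{\{f>s\}})\,ds\le\sqrt{N\cE_U(f)}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:weak}
(\Var f)^4\le2^{10}N^5\Phi_N^{-2}\,\cE_U(f).
\end{equation}

We prove the lemma, together with $\Phi_N\ge1/(10d^4)$, by induction on $N\le N_0$. The bound for $N-1$ and Claim 2 give $\Phi_N\ge\e^{-O(d^3)}$. Then \eqref{eq:weak} and Lemma~\ref{lem:bochner} prove the lemma for $N$ cells. For $\mu_U(\mathcal S)\in[\frac13,\frac23]$, it follows that $\frac29\le\Var\mathbf 1_{\mathcal S}\le2d^4\cE_U(\mathbf 1_{\mathcal S})+\e^{-d^4/5}$. Hence $\Phi_N\ge1/(10d^4)$.
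\end{proof}

\subsection{Spatial mixing and the algorithm}

\begin{lemma}\label{lem:spatial}
Let $U$ be small and $x\in\R^d$. The distributions $\mu_U$ and $\mu_{U\setminus B_x}$ can be coupled so that, with probability at least $1-\e^{-d^4/11}$, they agree at all distances greater than $2^d+1$ from $x$.
\end{lemma}

\begin{proof}
Let $0\le g\le1$ depend only on the points at those distances. Let $C\subseteq B_x$ have mass at most $1$, and let $f$ be the indicator that $C$ is empty.

Run the dynamics from $\eta$ and from $\eta+y$ with the same birth attempts and death clocks. A new disagreement requires a birth attempt within distance $1$ of an existing one. If $\|y-x\|>2^d+1$, reaching $C$ requires a chain of $k=2^d$ successive attempts. So for $s\le d^4$ we have $|D_yT_sf|\le(zs)^k/k!\le\e^{-2^d}$. With $t=d^4$, Lemma~\ref{lem:var} gives
\[
|\Cov(f,g)|\le|\Cov(T_tf,g)|+\int_0^tz\,\E\int_F|D_yT_sf\,D_yg|\,dy\,ds\le2\e^{-d^4/10}.
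\]
Now $\mu_{U\setminus C}(g)-\mu_U(g)=\Cov(f,g)/\E f$ and $\E f\ge1/\e$. Removing $B_x$ in $\lceil z\rceil$ such pieces bounds the total variation distance as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
We have $z\le(3/2-4\delta)^{d/2}$, and the rescaling changes $\ell$ only by a constant factor. Let $L=\lceil\e^{2d^2}\rceil$, so that cubes of side $L$ are small. A step of the block dynamics picks such a cube, with lowest corner uniform in $[-L,\ell)^d$, and resamples the configuration inside it. By rejection sampling, this takes constant expected time.

We apply path coupling \cite{BD} to $\eta$ and $\eta+x$, measuring distance by the size of the symmetric difference. With probability $\alpha=(L/(\ell+L))^d$, the cube contains $x$ and the two chains coalesce. With probability at most $3d\alpha/L$, the cube meets $B_x$ but does not contain $x$. Lemma~\ref{lem:spatial} and a volume bound then limit the expected number of new disagreements to
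\[
2(2^{d+1}+3)^d+2N_0\e^{-d^4/11}\le\e^{d^2}.
\]
So the expected distance contracts by a factor $1-\alpha/2$. Let $n=O(\ell^d)$, $n\ge2$, bound the number of points. We can therefore sample within total variation distance $\varepsilon'$ in $O(n\ln(n/\varepsilon'))$ steps, at every fugacity up to $\lambda$.

We finish with the standard product estimator. Let $\lambda_i=(1-1/n)^i\lambda$ and $Z_i=Z(\V,\lambda_i)$. For some $k=O(n\ln(n/\varepsilon))$ we have $1\le Z_k\le1+\varepsilon/4$. Draw independent configurations $\eta_i$ at fugacity $\lambda_i$, and let $Y=\prod_{i<k}(1-1/n)^{\#\eta_i}$. Then $\E Y=Z_k/Z_0$ and
\[
\frac{\E Y^2}{(\E Y)^2}=\prod_{i<k}\frac{Z_iZ_{i+2}}{Z_{i+1}^2}\le\frac{Z_0}{Z_1}\le4 .
\]
By Chebyshev's inequality, $O(\varepsilon^{-2})$ copies of $Y$ suffice. This needs $\widetilde O(n\varepsilon^{-2})$ samples, each of cost $\widetilde O(n)$.
\end{proof}

The algorithm only compares coordinates and distances of uniformly random points. For the cube, logarithmically many random bits per coordinate decide all comparisons with high probability. So the time bound also holds in a discrete model of computation.

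\section{Hardness above the threshold}

In this section, $z\ge\zeta^{d/2}$ for a fixed $\zeta>3/2$, and $m=d-6$ is large. Volumes in $\R^m$ are normalized by the unit ball of $\R^m$.

\subsection{Two sets that exclude each other}

\begin{lemma}\label{lem:sets}
There are $\beta,c>0$ and $\varrho<1$ such that the following holds for large $m$, with $M=\e^{\beta m}$. There are sets $S_+,S_-\subseteq\R^m$ of volume $\e^{O(m)}$, each a finite union of grid cubes of side $m^{-2}$, with these properties.
\begin{enumerate}
\item $\zeta^{m/2}|S_\pm|\ge\e^{cm}M$.
\item Each point of $S_\pm$ is within distance $1$ of at most a fraction $\e^{-cm}/M$ of the same set.
\item If $A_\pm\subseteq S_\pm$ have relative volume at least $1/m$, then at least a fraction $\e^{cm}/M$ of the pairs in $A_+\times A_-$ are within distance $\varrho$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sets will be typical sets of product measures, so we first work on $\R$ with Lebesgue measure. Let $g_t$ be the Gaussian density of variance $t$, let $\langle\phi,\phi'\rangle_t=\int\phi\,(g_t*\phi')$, and let $\Ent$ denote differential entropy. Given positive functions $\phi_\pm$ and $T>\delta>0$, let $(X_+,X_-)$ have density proportional to $\phi_+(x)\phi_-(y)g_T(x-y)$. Define
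\begin{gather*}
D=\E(X_+-X_-)^2,\qquad\chi(t)=\tfrac12\ln(2\pi t)+D/(2t),\\
E_\pm=\Ent(X_\pm)+\E\ln\phi_\pm(X_\pm)=\ln\langle\phi_+,\phi_-\rangle_T-\E\ln(g_T*\phi_\mp)(X_\pm),\\
I=E_++E_--\chi(T)-\ln\langle\phi_+,\phi_-\rangle_T,\qquad
I_\pm=2E_\pm-\chi(T\pm\delta)-\ln\langle\phi_\pm,\phi_\pm\rangle_{T\pm\delta}.
\end{gather*}
Here $I$ is the mutual information of $X_+$ and $X_-$.

\textbf{Step 1: choice of parameters.} We arrange that
\begin{equation}\label{eq:goal}
I<\min\{I_+,I_-\}\qquad\text{and}\qquad\zeta\,\e^{2(\Ent(X_\pm)-I)}>2\pi\e D .
\end{equation}
Start with $\phi_\pm=\phi=\e^{-x^2/2}(1+\alpha\cos x)$. For $\alpha=0$, we have $D=2T/(2+T)$, and the conditional variance of $X_\pm$ given $X_\mp$ is $T/(1+T)$. As $\zeta>3/2$, we can fix $T>2$ close to $2$ and a small $\alpha>0$ such that $T>2D$ and the second inequality in \eqref{eq:goal} holds.

The function $v=g_T*\phi$ is a Gaussian times $1+\alpha'\cos(x/(1+T))$ with $\alpha'>0$, so it has complex zeros. Hence the even function $u=\phi v\ln v$ is not entire. Otherwise $v'/v$, which has nonzero residues, would be the derivative of the meromorphic function $u/(\phi v)$. It follows that, for some $C>0$, there are arbitrarily large $\xi$ at which $\hat u(\xi)=\int u(x)\cos(\xi x)\,dx$ satisfies $|\hat u(\xi)|\ge\e^{-C\xi}$. For such a $\xi$, set
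\[
\delta=\e^{-3C\xi},\qquad\phi_-=g_\delta*\phi,\qquad\phi_+=(1+\theta\cos\xi x)\,\phi,\qquad|\theta|\le\e^{-C\xi}.
\]
For $t\ge1$ in a bounded range, a Gaussian integral shows that $g_t*\phi_+=(1+O(\e^{-\xi^2/5}))\,g_t*\phi$ pointwise. So the three inner products above equal $\langle\phi,\phi\rangle_{T+\delta}$, up to factors $1+o(\delta^2)$. Therefore
\[
I_++I_--2I=-\chi''(T)\,\delta^2+o(\delta^2),
\]
which is positive because $T>2D$. The second formula for $E_\pm$ gives
\[
I_+-I_-=-2\theta\,\hat u(\xi)/\langle\phi,\phi\rangle_T+O(\delta).
\]
By the intermediate value theorem, some admissible $\theta$ gives $I_+=I_-$. This proves \eqref{eq:goal} for large $\xi$. The inequalities are strict, so they persist when we restrict $\phi_\pm$ to a long compact interval.

\textbf{Step 2: typical sets.} Let $\mu_\pm$ be the density of $X_\pm$. Let $S_\pm$ be the set of vectors in the support of $\mu_\pm^{\otimes m}$ for which the empirical means of $\ln\mu_\pm$, $\ln\phi_\pm$ and $\ln(g_{T\pm\delta}*\phi_\pm)$ are within $m^{-1/3}$ of their expectations. Its Lebesgue measure is $\e^{m\Ent(X_\pm)+o(m)}$. Choose $\beta$ slightly above $I$, and then $D'$ slightly above $D$. At the end we divide all coordinates by $\sqrt{mD'}$ and keep the grid cubes contained in $S_\pm$, which loses a set of $\mu_\pm^{\otimes m}$-measure $o(1)$. Then (a) follows from \eqref{eq:goal}.

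For (b), fix $x\in S_+$, and compare with $\prod_i(g_{T+\delta}*\phi_+)(x_i)$. The fraction of $S_+$ within squared distance $mD'$ of $x$ is at most $\e^{m\kappa+o(m)}$, where
\[
\kappa=\chi(T+\delta)+O(D'-D)+\E\ln(g_{T+\delta}*\phi_+)(X_+)-E_+ .
\]
Jensen's inequality gives $E_++\E\ln(g_{T+\delta}*\phi_+)(X_+)\le\ln\langle\phi_+,\phi_+\rangle_{T+\delta}$. So $\kappa\le-I_++O(D'-D)<-\beta$. The same argument applies to $S_-$.

For (c), let $Y_\pm$ be uniform on $A_\pm$. Its relative entropy with respect to $\mu_\pm^{\otimes m}$ is some $K=o(m)$. By Marton's inequality \cite{Marton}, it can be coupled with a sample of $\mu_\pm^{\otimes m}$ so that on average at most $\sqrt{mK/2}$ coordinates differ. Attach $Y_+$ and $Y_-$ in this way, conditionally independently, to $m$ independent copies of $(X_+,X_-)$. Then $\|Y_+-Y_-\|^2=mD+o(m)$ with probability $1-o(1)$, and the mutual information of $Y_+$ and $Y_-$ is at most $mI$. By data processing, the same event has probability at least $\e^{-mI-o(m)}$ for independent $Y_\pm$. This gives (c) for any $\varrho\in(\sqrt{D/D'},1)$.
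\end{proof}

\subsection{Simulating an Ising model}

A \emph{layer} of type $\pm$ at $q\in\R^6$ is a set $S_\pm\times Q$, where $Q$ is a cube centered at $q$. By Lemma~\ref{lem:sets}(a), every mass up to $3M$ is attained by a cube of exponentially small side. Fix $w\in(0,\frac1{10})$ with $\varrho^2+3w^2<1$. Let $\mathbb L\subseteq\R^5$ be the product of the triangular lattice and $\mathbb Z^3$, scaled so that neighbors have distance $1+2w-m^{-10}$. We color its edges properly with $12$ colors, by direction and parity.

Let $\mathcal G$ be a finite subgraph of $\mathbb L$ with edge strengths $J_e\in\{1,J,J'\}$, where $J$ and $J'$ are constants. We build a region $\V_{\mathcal G}$ from the following parts.
\begin{itemize}
\item Each vertex $v$ gets a \emph{chain} of $N$ layers, with $N$ even. Layer $i$ lies at $(v,iw)$. It has type $(-1)^{i+1}$ and mass $M_i\in[M/2,3M]$.
\item A \emph{probe} on layer $i$ is an additional layer of the same type and of mass $1/m$, displaced by $w$ toward a neighbor of $v$. It faces a probe on layer $i$ of that neighbor. We count probes as part of their chain.
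\end{itemize}

Let $p_\pm$ be the probability that uniform points of two facing probes of type $\pm$ are within distance $1$. This happens when their components in $\R^m$ are within distance $(\sqrt2+o(1))m^{-5}$. As $S_\pm$ consists of cubes of side $m^{-2}$, we have $p_\pm\ge\e^{-m^2}$, and no point conflicts with more than a fraction $2p_\pm$ of the facing probe.

An edge $e$ gets $\lceil J_em^2/p_\pm\rceil$ facing pairs of each type. They sit on layers reserved for its color, and any two reserved layers are more than $2$ apart. Some $N\le\e^{2m^2}$ suffices. Different chains then interact only through facing probes.

Let $x_v$ be the configuration outside the probes, drawn from the Gibbs distribution of chain $v$ alone, independently for all $v$. Given these states, all probes are independent. Let $W_e(x_u,x_v)$ be the conditional probability that the probes of $e=uv$ have no conflict. Then
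\begin{equation}\label{eq:ising}
Z(\V_{\mathcal G})=\prod_vZ(\text{chain }v)\cdot\E\prod_{e=uv}W_e(x_u,x_v).
\end{equation}

\begin{lemma}\label{lem:chain}
The masses can be chosen so that the following holds as $d\to\infty$. Each chain has disjoint sets of \emph{good} states of sign $+$ and of sign $-$, each of probability $\frac12-o(1)$. We always have $\e^{-3J_e}\le W_e\le1$. For good states, $\ln W_e=-J_e\mathbf 1\{\text{the signs agree}\}+o(1)$.
\end{lemma}

\begin{proof}
Call one of the $N$ layers \emph{sparse} if it has at most $M/\sqrt{\ln m}$ points, and \emph{dense} otherwise.

\textbf{Step 1: dense layers block their neighbors.} Drop $j>M/\sqrt{\ln m}$ uniform points into $S_+$. Say that they cover the points of $S_-$ within distance $\varrho$. Suppose that a fraction at least $1/m$ of $S_-$ is still uncovered. By Lemma~\ref{lem:sets}(c), with probability at least $1-1/m$ the next point covers a fraction $\e^{cm}/M$ of the uncovered part. This can happen at most $j/2$ times. So a fraction $1/m$ stays uncovered with probability at most $(2/\sqrt m)^j$. The same holds with the types exchanged.

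Hence the dense configurations of a layer that leave a fraction $1/m$ uncovered have weight at most $\e^{-10M}$. If less is uncovered, the compatible dense configurations of a neighboring layer have weight at most $\e^{-10M}$. So with probability $1-o(1)$, every dense layer covers all but a fraction $1/m$ of the other set, and no two consecutive layers are dense.

\textbf{Step 2: gluing.} For an interval $I$, let $Z_\pm(I)$ be the weight of the configurations on the layers in $I$ and their probes in which all layers of type $\mp$ are sparse. For adjacent intervals, we claim that
\begin{equation}\label{eq:glue}
\e^{-o(M)}Z_\pm(I)Z_\pm(I')\le Z_\pm(I\cup I')\le Z_\pm(I)Z_\pm(I').
\end{equation}
The upper bound is clear. For the lower bound, draw independent configurations on $I$ and $I'$ proportionally to their weights. Both families are closed under deletion, so the intensities are at most $z$. Within distance $2$ of the junction, empty the probes and the layers of type $\mp$. Then delete all points that are still in conflict. By Lemma~\ref{lem:sets}(b), with probability at least $1/2$ we delete $o(M)$ points. They come from a region of mass $O(M)$, so the possible deleted sets have total weight $\e^{o(M)}$. This proves \eqref{eq:glue}.

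Applying the same deletion to a Poisson process gives $\ln Z_\pm(\{i\})=M_i+o(M)$ if layer $i$ has type $\pm$. For the other type, this logarithm is $o(M)$.

\textbf{Step 3: balancing.} Write $\ln Z_\pm([1,j])=g(j)\pm f(j)/2$. By Step 2, $f(j)-f(j-1)=(-1)^{j+1}M_j+o(M)$. By continuity, we can choose the masses one after another so that $f(j)=(-1)^{j+1}M$ for $1\le j<N$, and $f(N)=0$.

Take a configuration without consecutive dense layers, and cut it between any two consecutive sparse layers. Each piece $(i,j]$ is counted by $Z_\pm((i,j])$, where $\mp$ is the type of its sparse layers. By \eqref{eq:glue},
\[
\ln Z_\pm((i,j])=g(j)-g(i)\pm\tfrac12\big(f(j)-f(i)\big)+o(M).
\]
At a cut after layer $j$, the left piece has sign $(-1)^j$ and the right piece has the opposite sign. So the cut contributes $(-1)^jf(j)=-M$. The configurations with $k\ge1$ prescribed cuts thus have weight at most $\e^{g(N)-kM/2}$, and all configurations with a cut have weight $o(\e^{g(N)})$. As $Z_\pm([1,N])=\e^{g(N)}$, each of the two alternating patterns has probability $\frac12-o(1)$. The sign of a pattern is the type of its dense layers.

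\textbf{Step 4: probes.} Consider the pattern of sign $+$; the other is treated in the same way. By Step 1, each probe of type $-$ is blocked up to a fraction $1/m$.

Now take a probe on a layer $i$ of type $+$. If a point of another layer blocks part of the fiber of the probe over $y\in S_+$, then it blocks the whole fiber of layer $i$ over $y$. By Step 2, the configurations in which this happens for a fraction $\varepsilon$ of all $y$ have weight at most
\[
Z_+([1,i-1])\,\e^{(1-\varepsilon)M_i+1}\,Z_+([i+1,N])\le\e^{g(N)-\varepsilon M/2+o(M)} .
\]
Except with probability $\e^{-M}$, layer $i$ itself has at most $30M$ points. By Lemma~\ref{lem:sets}(b), they block a fraction $o(1)$ of the probe.

Let $\varepsilon\to0$ slowly. Then with probability $1-o(1)$, the chain is alternating, all probes of the type of its sign are free up to a fraction $o(1)$, and all other probes are blocked up to a fraction $o(1)$. We call such states good.

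A facing pair always conflicts with probability at most $p_\pm/m^2$. For good states, this probability is $(1-o(1))p_\pm/m^2$ if both signs equal the type of the pair, and it is $o(p_\pm/m^2)$ otherwise. Multiplying over the pairs proves the lemma.
\end{proof}

For fixed $d$ and $\lambda$ there are only finitely many different chains, so their descriptions are constants of the reduction. All estimates tolerate small perturbations, so we may take all coordinates rational.

\subsection{The reduction}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $H$ be a cubic graph on $n$ vertices, and let $\mathrm{opt}$ be the minimum number of edges that a cut leaves uncut. For some absolute constant $\varepsilon_0>0$, it is NP-hard to compute $\mathrm{opt}$ within $\varepsilon_0n$ \cite{AK}.

\textbf{Construction.} In the first three coordinates of $\mathbb L$, draw disjoint paths $P_v$ for $v\in H$. Each has at least $n$ vertices, and all lie in a box of polynomial size. For each edge $uv$ of $H$, one lattice edge joins a vertex of $P_u$ to a vertex of $P_v$. Using detours around triangles, we make both vertices have even positions on their paths. Path edges get strength $J$, and joining edges get strength $1$.

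Stack $n$ copies of this graph along the fourth coordinate, linked by edges of strength $J$. Each path becomes a rectangular grid, its \emph{ribbon}, and each edge of $H$ becomes $n$ \emph{contacts}. Finally, take two copies along the fifth coordinate, linked by edges of strength $J'$. This is $\mathcal G$. We build $\V_{\mathcal G}$ so that the two copies are exact mirror images.

Regard each pair of mirror chains as one \emph{site}, and absorb the factor $W_e$ between them into the law of the site. Exchanging the two states preserves this law. The interaction between two adjacent sites is a product of two factors $W_e$. It is preserved when we exchange the states at both sites.

A site is \emph{bad} unless its two states are good and have opposite signs. Under the law of the site, this has probability at most $2\e^{-J'}$. The \emph{spin} of a site that is not bad is the sign of its first state, times $(-1)^{\text{position}+\text{row}}$. A bad site gets a fair random spin, which the exchange also reverses. By Lemma~\ref{lem:chain}, between sites that are not bad, a ribbon edge contributes $\e^{-2J+o(1)}$ if the spins differ, and a contact contributes $\e^{-2+o(1)}$ if they agree. In the opposite cases, they contribute $\e^{o(1)}$.

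\textbf{Ribbons are ordered.} Fix $\varepsilon>0$. We choose $J$, then $J'$, and then $d$ large. We claim that, with or without the contacts, a given site is bad with probability at most $\varepsilon$, and two given sites of a ribbon have different spins with probability at most $\varepsilon$.

Given all other sites, a site is bad with probability at most $2\e^{-J'+24J+18}$. This proves the first part.

If two spins differ, then some minimal edge cut of the ribbon separates the two sites and consists of edges with different spins. Let $k$ be its size. If $k<n$, one side of the cut lies in a square of side $k$. So for every $k$, one side carries at most $3k$ contacts. Moreover, by planar duality there are at most $C^k$ such cuts, for an absolute constant $C$.

Fix a cut. For large $J'$, the probability that more than $k/10$ of its edges touch a bad site is at most $\e^{-Jk}$. Otherwise, exchange the states at all sites on the side with few contacts. For $J\ge100$, this multiplies the weight by at least
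\[
\exp\big(0.9k(2J-1)-0.6kJ-18k\big)\ge\e^{Jk}.
\]
So the spins differ with probability at most $\sum_{k\ge1}2C^k\e^{-Jk}\le\varepsilon$.

\textbf{Reading off the cut.} Let $\mathcal R$ be $Z(\V_{\mathcal G})$ divided by the partition functions of the $n$ ribbons, each taken with its mirror image and all probes. Let $W$ be the product of all contact factors. Write $\E_1$ and $\E_0$ for expectations with and without the contacts. By \eqref{eq:ising}, $\mathcal R=\E_0W=1/\E_1[W^{-1}]$.

Fix one site in each ribbon. Their spins define a cut of $H$. By Jensen's inequality and the claim above,
\[
\ln\mathcal R\le\E_1\ln W\le-2n\cdot\mathrm{opt}+O(\varepsilon n^2).
\]
Without the contacts, this cut is uniformly random. By symmetry, conditioning on it does not affect the claim. We condition on an optimal cut and apply Jensen's inequality again, which gives
\[
\ln\mathcal R\ge-n\ln2-2n\cdot\mathrm{opt}-O(\varepsilon n^2).
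\]
The implied constants are absolute. Approximating $n+1$ partition functions within a factor $2$ therefore determines $\mathrm{opt}$ within $O(\varepsilon n)+O(1)$. All these regions consist of polynomially many boxes in a cube of polynomial side length. For small $\varepsilon$, an algorithm as in the theorem would give $\mathrm{NP}\subseteq\mathrm{BPP}$, and hence $\mathrm{NP}=\mathrm{RP}$.
\end{proof}

\end{document}
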